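# Pointwise stability of linear finite elements on arbitrarily graded triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The classical estimates for the Ritz projection in $L^\infty$ and $W^{1,p}$ assume that the mesh is quasi-uniform or has restricted grading. It has been an open question whether shape regularity alone suffices. We show that it does not, in $L^\infty$ or in $W^{1,p}$ for any $p\ne2$. For large $p$, stability fails even on meshes generated by newest vertex bisection. We also prove the estimates for linear elements in the plane, with no restriction on the grading, whenever the circumcentric dual cells have uniformly positive area. This covers all shape-regular Delaunay meshes and all meshes with minimum angle above $30^\circ$.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded Lipschitz polygon of diameter $D$. Let $\mathcal T$ be a conforming triangulation with all angles at least $\theta>0$. A family of meshes is *shape regular* if one $\theta$ serves for all of them. Write $h$ for the piecewise constant function giving the diameters of the triangles, and $h_{\min},h_{\max}$ for its extreme values.

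Let $V\subset H^1_0(\Omega)$ be the space of continuous piecewise affine functions, and put $a(u,v)=\int\nabla u\cdot\nabla v$. The Ritz projection $R:W^{1,1}_0(\Omega)\to V$ is defined by
$$a(Ru,v)=a(u,v)\qquad(v\in V).$$
Thus $Ru$ is the finite element solution of the Poisson problem whose exact solution is $u$. We write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm.

### Previous results

*Quasi-uniform meshes.* Schatz [16] proved best approximation in $L^\infty$ on polygons up to a logarithm, which cannot be removed (Haverkamp [11]). Rannacher and Scott [15] proved stability in $W^{1,p}$ on convex polygons. Diening, Rolfes and Salgado [5] bounded $|\nabla Ru|$ pointwise by the maximal function of $\nabla u$; see also [6].

*Restricted grading.* If the mesh size varies sufficiently slowly, there are estimates in $L^\infty$ (Eriksson [9]), in $W^{1,\infty}$ (Demlow, Leykekhman, Schatz and Wahlbin [3]), and in $L^2$ with the local mesh size (Demlow and Stevenson [4], Makridakis [14]). Li [12] proved $W^{1,p}$ stability for prescribed gradings towards the corners of a convex polygon.

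*Arbitrary grading.* Badr and Russ [1] obtained $W^{1,p}$ stability for $p$ close to $2$. Diening and Storn [8] obtained stability in fractional norms close to the energy norm. Diening, Scharle and Süli [7] proved Hölder bounds on nonobtuse meshes. They also ask explicitly whether the classical results can be derived assuming shape regularity only. The question matters because adaptive refinement does not keep the grading mild. Gantumur's recent theory of adaptive methods in $W^{1,p}$ [10], for example, takes uniform stability over all admissible meshes as a hypothesis.

### New results

For an interior vertex $z$, let $h_z$ be the largest diameter of a triangle at $z$, and put
$$A_z=\frac18\sum_{e\ni z}|e|^2(\cot\alpha_e+\cot\alpha_e'),$$
where $\alpha_e,\alpha'_e$ are the angles opposite the edge $e$. This is the signed area of the circumcentric dual cell. Our mesh condition is that, for some $\kappa>0$,
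$$A_z\ge\kappa h_z^2\quad\text{at every interior vertex }z.\tag{A}$$

Condition (A) holds with $\kappa=\kappa(\theta)$ in two important cases. Denote the angles of a triangle at $z$ by $A,B,C$, with $A$ at $z$.

* **Delaunay meshes**, meaning $\alpha_e+\alpha_e'\le\pi$ on interior edges. The numbers $\cot\alpha_e+\cot\alpha'_e$ are nonnegative, and their sum is $\sum_T\sin A/(\sin B\sin C)\ge\sin\theta$. This case includes all nonobtuse meshes, such as the usual bisection meshes of right isosceles triangles.
* **All meshes with $\theta>30^\circ$.** A triangle of circumradius $\varrho$ contributes $\frac12\varrho^2\sin A\cos(B-C)$ to $A_z$, and $|B-C|\le\pi-3\theta<\pi/2$.

**Theorem 1.** *Assume (A). The following estimates hold with constants depending only on $\Omega,\theta,\kappa$, and in (c) also on $p$.*

*(a) On every polygon, for $u\in H^1_0\cap L^\infty$,*
$$\|u-Ru\|_\infty\le C\Big(1+\log\frac D{h_{\min}}\Big)\inf_{v\in V}\|u-v\|_\infty .$$

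*If $\Omega$ is convex, then also:*

*(b) $\|Ru\|_2\le C(\|u\|_2+\|h\nabla u\|_2)$ for $u\in H_0^1$, and $\|u-Ru\|_2\le C\|h^2\nabla^2u\|_2$ for $u\in H^2\cap H^1_0$.*

*(c) $\|\nabla Ru\|_p\le C\|\nabla u\|_p$ for $u\in W^{1,p}_0$ and every $1<p<\infty$.*

*(d) $\|\nabla Ru\|_\infty\le C\big(1+\log(h_{\max}/h_{\min})\big)\|\nabla u\|_\infty$ for $u\in W^{1,\infty}\cap H^1_0$.*

None of these estimates holds under shape regularity alone. Let $Q=(-1,1)^2$, and write $R_n$ for the Ritz projections on a sequence of meshes with $h_{\min}\to0$.

**Theorem 2.**

*(a) There are a shape-regular sequence on $Q$, constants $c,\varepsilon>0$, and Lipschitz functions $u_n\in H_0^1(Q)$ with $\|u_n\|_\infty\le1$ and $\|u_n-R_nu_n\|_\infty\ge ch_{\min}^{-\varepsilon}$.*

*(b) For every $p\in(1,\infty)\setminus\{2\}$ there is a shape-regular sequence on $Q$ for which the $R_n$ are not uniformly bounded on $W_0^{1,p}$. For $p>2$, the finite element approximations $v_n$ of the harmonic polynomial $xy$ satisfy $\|\nabla v_n\|_p\ge ch_{\min}^{-\varepsilon}$ for some $c,\varepsilon>0$.*

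*(c) There are a convex quadrilateral, an initial mesh of four triangles, a sequence of its newest vertex bisection refinements, and $f\in C_c^\infty$, such that the solution $u\in H_0^1\cap W^{1,\infty}$ of $-\Delta u=f$ satisfies $\|\nabla R_nu\|_p\to\infty$ for all $p\ge23$. The estimates in Theorem 1(b) also fail on this sequence.*

*(d) The logarithm in Theorem 1(d) is attained on bisection meshes of right isosceles triangles. In particular, the pointwise bound of [5] does not extend to these meshes.*

We treat only linear elements in two dimensions. Condition (A) is sufficient, and we do not claim that it is necessary or that $30^\circ$ is the smallest admissible angle bound.

### Method

Li, Wan, Yin and Zhao [13] study $-\Delta u=\delta_\gamma$ for a segment $\gamma$. They rewrite the line source as a transmission condition and prove estimates weighted by the distance to its endpoints. The admissible weights are determined by the eigenvalues $k^2$ of the angular operator.

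We apply this idea to the finite element function itself. Its Laplacian is a sum of line Dirac sources on the edges, and every vertex is an endpoint. The angular analysis at homogeneity one has a single negative mode, $k=0$. Condition (A) allows the Galerkin equation to control that mode. The result is a weighted discrete analogue of the Miranda–Talenti inequality.

The vertex argument is akin to the Wirtinger proof of Minkowski's mixed area inequality. We also use Widman's hole-filling technique. The counterexamples exploit the rigidity of flat triangles, familiar from the example of Babuška and Aziz. The iteration in §5.1 is in the spirit of laminate proofs of Ornstein's $L^1$ non-inequality.

## 2. Line sources and a weighted estimate

In §§2–4 we assume (A), and $c,C$ depend only on $\Omega,\theta,\kappa$. The triangles at any vertex are bounded in number and comparable in size. Sums over $e$ run over interior edges.

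Let $v$ be continuous and piecewise affine. Let $j_e=j_e(v)$ be the jump of its normal derivative across $e$, signed so that $\Delta v=\sum_ej_e\delta_e$ in $\Omega$. Then
$$a(u,v)=-\sum_ej_e\int_eu\qquad(u\in W_0^{1,1}).\tag{2.1}$$
For every vertex put $J_z=\sum_{e\ni z}j_e^2$. For an interior vertex with hat function $\lambda_z$, put $b_z(v)=a(v,\lambda_z)$. By (2.1) and the cotangent formula,
$$b_z(v)=-\frac12\sum_{e\ni z}|e|j_e=\frac12\sum_{e=zz'}(\cot\alpha_e+\cot\alpha_e')\,(v(z)-v(z')).\tag{2.2}$$

Now let $v\in V$. In polar coordinates about a vertex $z$ we have $v=v(z)+rf(\varphi)$. The profile $f$ is periodic if $z$ is interior. If $z\in\partial\Omega$, it vanishes at both ends of its interval. The transmission conditions read
$$f''+f=\sum_{e\ni z}j_e\delta_{\varphi_e}.$$
Define
$$W(f,g)=\int(f'g'-fg)\,d\varphi,\qquad W(f)=W(f,f),$$
and write $W_z$ for $W(f)$ at the vertex $z$. If $g$ is periodic, or respectively vanishes at the ends, then
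$$W(f,g)=-\sum_{e\ni z}j_e\,g(\varphi_e).\tag{2.3}$$

**Lemma 2.1.** *At an interior vertex, $cJ_z\le W_z+Ch_z^{-2}b_z(v)^2$. At a boundary vertex with interior angle at most $\pi$, $cJ_z\le W_z$.*

*Proof.* On each triangle $f'^2+f^2=|\nabla v|^2$ is constant, and each angle is at least $\theta$. Subtracting a linear function does not change the jumps. Therefore
$$J_z\le C\|f-\ell\|_{H^1}^2\qquad\text{for all }\ell\in\operatorname{span}\{\cos\varphi,\sin\varphi\}.\tag{2.4}$$

Let $z$ be interior. Write $f=f_0+f_1+f_2$, where $f_0$ is the mean, $f_1$ is the first harmonic, and $f_2$ contains the frequencies at least two. Then
$$W(f)=W(f_2)-2\pi f_0^2,\qquad W(f_2)\ge\tfrac35\|f_2\|_{H^1}^2\ge cJ_z.\tag{2.5}$$

Let $g=g_0+g_1+g_2$ be the profile of the nodal interpolant of $|x-z|^2/h_z$. It is bounded by $C$, and $g(\varphi_e)=|e|/h_z$. Equations (2.2) and (2.3) give
$$W(f,g)=2b_z(v)/h_z,\qquad W(g)=-8A_z/h_z^2\le-8\kappa .$$
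Hence $8\kappa\le2\pi g_0^2\le C$, and $W(g_2)\le\tau^2\,2\pi g_0^2$ for some $\tau=\tau(\theta,\kappa)<1$.

We have $2\pi f_0g_0=W(f_2,g_2)-2b_z(v)/h_z$. The form $W$ is positive on frequencies at least two, so Cauchy–Schwarz yields
$$\sqrt{2\pi}\,|f_0|\le\tau W(f_2)^{1/2}+C|b_z(v)|/h_z .$$
Thus $W(f)\ge\frac12(1-\tau^2)W(f_2)-Ch_z^{-2}b_z(v)^2$. With (2.5), this proves the first claim.

At a boundary vertex with angle $\omega$, expand $f$ in the functions $\sin(k\pi\varphi/\omega)$. If $\omega<\pi$, then $z$ is one of the finitely many corners of $\Omega$, and $W(f)\ge c\|f\|_{H^1}^2$. If $\omega=\pi$, then $W(f)\ge\frac35\|f-\ell\|_{H^1}^2$, where $\ell$ is the first term of the expansion. In both cases apply (2.4). ∎

For an edge $e=zz'$, let $t_e=(z'-z)/|e|$. The profile at $z$ takes the value $\nabla v\cdot t_e$ on $e$, and the profile at $z'$ takes the opposite value. So (2.3) with $g=f$ gives, for arbitrary numbers $w_z$ and $\xi=0$,
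$$\sum_zw_zW_z=\sum_{e=zz'}(w_{z'}-w_z)\,j_e\,(\nabla v-\xi)\cdot t_e .\tag{2.6}$$

This identity remains true for every $\xi\in\mathbb R^2$ that is normal to each side of $\Omega$ containing a vertex with $w_z\neq0$. Indeed, at each vertex with $w_z\ne0$ the function $g=\xi\cdot(\cos\varphi,\sin\varphi)$ is admissible in (2.3), and $W(f,g)=0$ because $g''+g=0$.

**Proposition 2.2.** *Let $\eta\ge0$ be Lipschitz and vanish at the re-entrant corners of $\Omega$. Let $S_\eta$ be the union of the triangles on whose vertices $\eta$ is not constant. Then, for all $v\in V$,*
$$\sum_z\eta(z)^2J_z\le C\sum_{z\text{ interior}}\frac{\eta(z)^2b_z(v)^2}{h_z^2}+C\operatorname{Lip}(\eta)^2\|\nabla v\|_{L^2(S_\eta)}^2 .\tag{2.7}$$

*Proof.* Take $w_z=\eta(z)^2$ and $\xi=0$ in (2.6). We have $|w_{z'}-w_z|\le\operatorname{Lip}(\eta)\,|e|\,(\eta(z)+\eta(z'))$. So the right side of (2.6) is at most
$$C\operatorname{Lip}(\eta)\Big(\sum_z\eta(z)^2J_z\Big)^{1/2}\|\nabla v\|_{L^2(S_\eta)}.$$
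Apply Lemma 2.1 to the left side and use Young's inequality. ∎

We will also use the elementary bound
$$\sum_e|e|^2j_e^2\le C\|\nabla v\|_2^2.\tag{2.8}$$

## 3. Proof of Theorem 1(a) and (b)

**(a)** Put $L=1+\log(D/h_{\min})$. Fix an interior vertex $z_0$ and define $g\in V$ by $a(g,v)=v(z_0)$ for $v\in V$.

The inequalities $\|v\|_\infty\le Ch_{\min}^{-2/q}\|v\|_q$ and $\|v\|_q\le C\sqrt q\,\|\nabla v\|_2$, with $q=2L$, give the usual bound $\|v\|_\infty\le CL^{1/2}\|\nabla v\|_2$ on $V$. Since $\|\nabla g\|_2^2=g(z_0)$, it follows that $\|\nabla g\|_2^2\le CL$.

Let $Z$ consist of $z_0$ and the re-entrant corners. Apply (2.7) to $g$ with $\eta=\operatorname{dist}(\cdot,Z)$. The first term on the right vanishes, because $b_z(g)=0$ for $z\ne z_0$. Set $\sigma_e=|e|+\operatorname{dist}(e,Z)$. Together with (2.8), we obtain
$$\sum_e\sigma_e^2j_e(g)^2\le CL.$$
Comparing each edge with an adjacent triangle gives
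$$\sum_e\frac{|e|^2}{\sigma_e^2}\le C\int_\Omega\frac{dx}{(h_{\min}+\operatorname{dist}(x,Z))^2}\le CL.$$
By Cauchy–Schwarz, $\sum_e|e||j_e(g)|\le CL$. Hence (2.1) gives
$$|Ru(z_0)|=|a(u,g)|\le CL\|u\|_\infty .$$
Apply this bound to $u-v$, with $v\in V$. ∎

**(b)** For $f\in L^2$, define $g\in V$ by $a(g,v)=\int fv$. Then $\sum_zh_z^{-2}b_z(g)^2\le C\|f\|_2^2$. Since $\Omega$ is convex, we may take $\eta=1$ in (2.7), which gives
$$\sum_ej_e(g)^2\le C\|f\|_2^2 .$$
Now $\int f\,Ru=a(u,g)=-\sum_ej_e(g)\int_eu$. By duality and the scaled trace inequality,
$$\|Ru\|_2^2\le C\sum_e\Big|\int_eu\Big|^2\le C\big(\|u\|_2^2+\|h\nabla u\|_2^2\big).$$
For the second estimate, apply this to $u-Iu$, where $I$ is nodal interpolation. ∎

## 4. Proof of Theorem 1(c) and (d)

In this section $\Omega$ is convex, and $x,x'$ denote points interior to triangles. The piecewise affine function with nodal values $h_z$ (defined also at boundary vertices) is comparable to $h$ and has bounded gradient. Hence, for some $C_0\ge1$,
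$$h(x')\le C_0\big(h(x)+|x-x'|\big).\tag{4.1}$$
Consequently there is $\Lambda\ge2$ such that
$$r\ge h(x)\quad\Longrightarrow\quad\text{every triangle meeting }B(x,2r)\text{ lies in }B(x,\Lambda r).\tag{4.2}$$

**Lemma 4.1.** *There is $\alpha>0$ with the following property. Let $0<\rho\le D$ and $v\in V$, and suppose $b_z(v)=0$ at all interior vertices in $B(x,\rho)$. Then*
$$|\nabla v(x)|\le\frac{C\|\nabla v\|_2}{\rho+h(x)} .\tag{4.3}$$
*If $d:=h(x)+|x-x'|\le\rho/2$, then*
$$|\nabla v(x)-\nabla v(x')|\le C\Big(\frac d\rho\Big)^\alpha\frac{\|\nabla v\|_2}\rho .\tag{4.4}$$

*Proof.* Write $B_r=B(x,r)$ and $\Omega_r=\Omega\cap B_r$. Put
$$G=\nabla v,\qquad M=\|G\|_2/\rho,\qquad J(r)=\sum_{z\in B_r}J_z .$$
Proposition 2.2, with a cutoff between $B_{\rho/2}$ and $B_\rho$, gives
$$J(\rho/2)\le CM^2.\tag{4.5}$$

*Step 1: a Poincaré inequality.* Let $h(x)\le r\le\rho/(2\Lambda)$, and let $G_r$ be the mean of $G$ on $\Omega_{2r}$. This set is convex and contains a disc of radius $cr$. So the Sobolev–Poincaré and trace inequalities for $BV$ functions hold on it with uniform constants. With (4.2), they give
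$$\|G-G_r\|_{L^2(\Omega_{2r})}+\|G-G_r\|_{L^1(\partial\Omega\cap B_{2r})}\le C\sum_{e\cap B_{2r}\ne\emptyset}|e||j_e|\le CrJ(\Lambda r)^{1/2}.\tag{4.6}$$

A side of $\Omega$ that meets $B_{3r/2}$ has length at least $cr$ inside $B_{2r}$, and $G$ is normal to it. By (4.6), the component of $G_r$ along that side is at most $CJ(\Lambda r)^{1/2}$ in absolute value.

Let $\xi$ be the projection of $G_r$ onto the space of vectors normal to all these sides. Since $\Omega$ has finitely many sides, $|G_r-\xi|\le CJ(\Lambda r)^{1/2}$. Therefore
$$\|G-\xi\|_{L^2(\Omega_{2r})}\le CrJ(\Lambda r)^{1/2}.\tag{4.7}$$

*Step 2: hole filling.* Use (2.6) with this $\xi$ and a cutoff $w\ge0$ that equals $1$ on $B_r$, vanishes outside $B_{3r/2}$, and has Lipschitz constant $2/r$.

Every contributing edge has an endpoint in $B_{\Lambda r}\setminus B_r$. It also has an endpoint in $B_{3r/2}$, so by (4.2) a fixed fraction of each adjacent triangle lies in $\Omega_{2r}$. Since $G$ is constant on triangles, Lemma 2.1, Cauchy–Schwarz and (4.7) give
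$$J(r)\le C\big(J(\Lambda r)-J(r)\big)^{1/2}J(\Lambda r)^{1/2}.$$
It follows that $J(r)\le\tau_0J(\Lambda r)$ for a fixed $\tau_0<1$. Iteration and (4.5) yield $\alpha>0$ such that
$$J(r)\le C(r/\rho)^{2\alpha}M^2\qquad(h(x)\le r\le\rho/2).$$

*Step 3: conclusion.* Insert this in (4.6) and compare the means at successive dyadic radii, down to radius $h(x)$. At that radius the triangle containing $x$ fills a fixed fraction of $\Omega_{2h(x)}$. Summing the geometric series gives
$$\|G-G(x)\|_{L^2(\Omega_{2r})}\le Cr(r/\rho)^\alpha M\qquad\big(h(x)\le r\le\rho/(2\Lambda)\big).\tag{4.8}$$

If $\rho\ge2\Lambda h(x)$, taking $r=\rho/(2\Lambda)$ proves (4.3). Otherwise (4.3) follows from $|G(x)|\le C\|G\|_2/h(x)$.

For (4.4), note that the hypothesis also holds on $B(x',\rho/2)$. Put $r=C_0d$, so that $r\ge\max\{h(x),h(x'),|x-x'|\}$. If $r\le\rho/(4\Lambda)$, apply (4.8) at both points and compare on $\Omega\cap B(x,r)$. Otherwise $d\ge c\rho$, and (4.3) at both points suffices. ∎

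Let $\Pi$ be the orthogonal projection of $L^2(\Omega)^2$ onto $\nabla V$. It has a piecewise constant matrix kernel $K(x,y)=K(y,x)^T$, and $\nabla Ru(x)=\int K(x,y)\nabla u(y)\,dy$.

Suppose that $F$ vanishes on $B(x,s)$, where $s\ge\Lambda h(x)$, and write $\Pi F=\nabla v$. By (4.2), $b_z(v)=0$ at the interior vertices in $B(x,s/\Lambda)$. Lemma 4.1 and duality therefore give
$$\|K(x,\cdot)\|_{L^2(\Omega\setminus B(x,s))}\le\frac C{s+h(x)}\qquad(s\ge0),\tag{4.9}$$
$$\|K(x,\cdot)-K(x',\cdot)\|_{L^2(\Omega\setminus B(x,s))}\le\frac Cs\Big(\frac ds\Big)^\alpha\qquad(s\ge2\Lambda d),\tag{4.10}$$
where $d=h(x)+|x-x'|$. For $s<\Lambda h(x)$, (4.9) is just the inverse inequality. For $s>D$, both statements are vacuous.

**Proof of (c).** We verify Hörmander's condition
$$\int_{\{y\in\Omega:\ |y-x|>2|x-x'|\}}|K(x,y)-K(x',y)|\,dy\le C.$$
On $|y-x|\ge2\Lambda d$, use (4.10) and Cauchy–Schwarz on dyadic annuli. The remaining region has area at most $Cd^2$. On it, both kernels have $L^2$ norm at most $C/d$, by (4.1) and (4.9) with $s=|x-x'|$.

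The set $\Omega$ with Lebesgue measure is a space of homogeneous type, and $\Pi$ is a contraction on $L^2$. By the Calderón–Zygmund theorem [2, Ch. III], an $L^2$-bounded operator on such a space whose kernel satisfies Hörmander's condition is bounded on $L^p$ for $1<p\le2$. The bound depends only on $p$, the space, and these two constants. Self-adjointness gives the range $2<p<\infty$. ∎

**Proof of (d).** Fix $x$ and a unit vector $\xi$. Define $g\in V$ by $a(g,v)=\xi\cdot\nabla v(x)$, so that $\nabla g=K(x,\cdot)^T\xi$. By (2.1),
$$|\xi\cdot\nabla(Ru-Iu)(x)|=|a(u-Iu,g)|\le C\|\nabla u\|_\infty\sum_zh_z^2J_z(g)^{1/2}.\tag{4.11}$$
By Cauchy–Schwarz, (2.8) and (4.9), the vertices in $B(x,2\Lambda h(x))$ contribute at most $Ch(x)\|\nabla g\|_2\le C$ to the sum.

For $s\ge2\Lambda h(x)$, apply (2.7) with $\eta=0$ on $B(x,s/2)$, $\eta=1$ outside $B(x,s)$, and $\operatorname{Lip}(\eta)=2/s$. The numbers $b_z(g)$ vanish except at the vertices of the triangle containing $x$, where $\eta=0$. By (4.2), $S_\eta$ does not meet $B(x,s/\Lambda)$. So (4.9) gives
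$$\sum_{z\notin B(x,s)}J_z(g)\le Cs^{-4}.$$
Moreover, $\sum_{z\in B(x,2s)}h_z^4\le Cs^2\min\{s,h_{\max}\}^2$. Hence the annulus $s\le|z-x|<2s$ contributes at most $C\min\{1,h_{\max}/s\}$ to the sum in (4.11).

Summing over dyadic $s$ gives $C(1+\log(h_{\max}/h(x)))$. Since $\|\nabla Iu\|_\infty\le C\|\nabla u\|_\infty$, the proof is complete. ∎

## 5. Proof of Theorem 2

Write $E(v)=\int|\nabla v|^2$. A continuous piecewise affine function is *discrete harmonic* if $b_z(v)=0$ at all interior vertices. Equivalently, it minimizes $E$ among such functions with the same boundary values. For an interior edge $e=zz'$, let $\beta_e=\lambda_z\lambda_{z'}$. This function vanishes on all other edges, and $\int_e\beta_e=|e|/6$. From now on $(x,y)$ are Cartesian coordinates.

### 5.1. Part (a): the maximum norm

Let $\gamma$ be the segment from $(-\frac12,-\frac12)$ to $(\frac12,\frac12)$. Let $X$ be the closed affine space of functions in $H^1(Q)$ that equal $xy$ on $\partial Q$ and are affine along $\gamma$. It contains $v_0=1-|x-y|$. Let $U$ minimize $E$ on $X$.

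**Lemma 5.1.** $\displaystyle\int_{Q\setminus\gamma}|U_{xy}|>4$.

*Proof.* By uniqueness, $U$ is symmetric about both diagonals. So it equals a constant $U_0$ on $\gamma$. It is harmonic in $Q\setminus\gamma$. Odd reflection of $U-xy$ and of $U-U_0$ shows that $U$ is smooth up to $\partial Q$ and up to each open face of $\gamma$.

Near a tip, take polar coordinates with $\gamma$ at $\varphi=\pm\pi$. The square root map, reflection and symmetry give a convergent expansion
$$U-U_0=\sum_{k\ge1,\ k\text{ odd}}a_kr^{k/2}\cos(k\varphi/2).$$
In particular, $\nabla U=O(r^{-1/2})$ and $\nabla^2U=O(r^{-3/2})$.

Use orthonormal coordinates $(s,t)$ with $\gamma\subset\{t=0\}$, and put $F(s)=U_t(s,0+)$. Variation by a cutoff equal to one near $\gamma$ shows that $\int_\gamma F=0$. The divergence theorem now gives
$$\int_{Q\setminus\gamma}U_{xy}=4+\int_\gamma F=4 .$$

It remains to exclude that $U_{xy}\ge0$ everywhere. Suppose this holds. By harmonicity, $U_{xy}=U_{ss}$. Near each tip,
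$$U_{ss}=-\tfrac14a_1r^{-3/2}\cos(3\varphi/2)+O(r^{-1/2}).$$
The cosine takes both signs, so $a_1=0$. Thus $F$ tends to zero at both tips.

Also $U_{ss}=0$ on $\gamma$, so $F''=\partial_tU_{ss}(s,0+)\ge0$. A convex function with zero end values and zero integral vanishes. Hence $U-U_0$ has zero Cauchy data on $\gamma$, and $U$ is constant. This contradicts its boundary values. ∎

By the lemma, we can fix $q>1$ and $\psi\in C_c^\infty(Q\setminus\gamma)$ such that
$$|\psi|\le1,\qquad-\int U_x\psi_y>4q.\tag{5.1}$$

**The meshes.** Take the square grid of width $\delta=1/(2N)$, with $N$ large. Call a closed grid square a *cell* if it lies in $Q\setminus\gamma$. Triangulate the part of $Q$ outside the cells, using as vertices only the corners of $Q$, the tips of $\gamma$, and corners of cells. Require that $\gamma$ is a single edge and that no triangle crosses the diagonal $x=y$. This is possible because every plane straight-line graph extends to a triangulation of its convex hull without new vertices.

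Let $\mathcal M_0$ consist of the two triangles cut out by that diagonal. Define $\mathcal M_n$ by keeping the fixed triangulation outside the cells and putting a scaled translate of $\mathcal M_{n-1}$ in each cell.

Every $\mathcal M_n$ has exactly four boundary vertices, so these meshes are conforming. They are nested and contain finitely many shapes of triangles. Moreover, $h_{\min}$ is comparable to $(\delta/2)^n$.

**Amplification.** Let $v_n$ be discrete harmonic on $\mathcal M_n$ with boundary values $xy$. For $n=0$ this is the function $v_0$ above. For $n\ge1$, let $\tilde v_n$ be obtained by replacing $v_n$ in each cell by its bilinear interpolant. That interpolant is harmonic and has the same trace as $v_n$ on the boundary of the cell. Thus $\tilde v_n\in X$ and $E(\tilde v_n)\le E(v_n)\le E(v_1)$. Consequently,
$$E(\tilde v_n-U)=E(\tilde v_n)-E(U)\le E(v_1)-E(U).\tag{5.2}$$

The right side tends to zero as $\delta\to0$. To see this, let $\chi\in C_c^\infty(Q)$ equal one near $\gamma$. Then $U-v_0-(U_0-1)\chi\in H_0^1(Q\setminus\gamma)$. So $U$ is an $H^1$ limit of functions $v_0+\phi$, with $\phi\in C_c^\infty(Q)$ constant near $\gamma$. For fixed $\phi$ and small $\delta$, the function $\phi$ is constant on every triangle outside the cells. Its interpolant on $\mathcal M_1$ therefore converges to $\phi$ in $H^1$, and $\limsup E(v_1)\le E(v_0+\phi)$.

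For a cell $K$, put $m_K=\int_K\partial_{xy}\tilde v_n$. This is the alternating sum of the four corner values. By (5.1) and (5.2), we can fix $\delta$ so small that the cells cover a neighbourhood of $\operatorname{supp}\psi$ and, for every $n\ge1$,
$$\sum_K|m_K|\ge\sum_K\int_K\psi\,\partial_{xy}\tilde v_n=-\int\psi_y\,\partial_x\tilde v_n\ge4q .$$
The equality holds because $\partial_x\tilde v_n$ is continuous across horizontal sides of cells.

On $K$, the function $v_n$ is an affine function plus $m_K/4$ times a copy of $v_{n-1}$. The total mass of the line sources,
$$\mathfrak m_n=\sum_e|e||j_e(v_n)|,$$
is invariant under rescaling the domain and under adding affine functions. Hence $\mathfrak m_n\ge q\,\mathfrak m_{n-1}$. Since $\mathfrak m_0=8$, we have $\mathfrak m_n\ge8q^n$.

**Conclusion.** Put $u_n=-3\sum_e\operatorname{sgn}(j_e(v_n))\beta_e$. Then $\|u_n\|_\infty\le1$, and $a(u_n,v_n)=\mathfrak m_n/2$ by (2.1). Since $v_n$ is discrete harmonic and $v_n-v_0\in V$,
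$$4q^n\le a(u_n-R_nu_n,v_n)=a(u_n-R_nu_n,v_0)\le8\|u_n-R_nu_n\|_\infty .$$
This proves (a). ∎

### 5.2. Part (b): every $p\neq2$

First let $p>2$. For $0<\delta<\frac12$, consider the trapezoid $Z=\{\delta<x<1,\ |y|<x\}$ and the function
$$\zeta(x,y)=\frac yx\,\frac{1-x}{1-\delta}.$$
It is affine on each side of $Z$, and $\int_Z|\nabla\zeta|^2\le C\log(1/\delta)$ with an absolute constant.

Let $\zeta_0$ be its interpolant on a division of $Z$ into two triangles. Approximate $\zeta-\zeta_0\in H^1_0(Z)$ by a compactly supported piecewise affine function, and add $\zeta_0$. The creases of the sum meet $\partial Z$ only at corners. We thus obtain a triangulation of $Z$, with only four boundary vertices, on which the discrete harmonic extension $w$ of $\zeta|_{\partial Z}$ satisfies
$$E_*:=\int_Z|\nabla w|^2\le C\log(1/\delta).$$
The boundary values give $\int_Zw_y=1-\delta$.

Let $\mathcal M_0$ be $Q$ cut along both diagonals. Let $\mathcal M_n$ consist of the four quarter-turn copies of the mesh of $Z$, together with $\delta\mathcal M_{n-1}$ on $\delta Q$. For fixed $\delta$, these meshes are nested and shape regular, and $h_{\min}$ is comparable to $\delta^n$.

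Let $v_n$ be discrete harmonic on $\mathcal M_n$ with boundary values $xy$. It changes sign under a quarter turn. In particular $|\nabla v_0|=1$, and so $E(v_n)\le4$. The values of $v_n$ at the corners of $\delta Q$ have the form $c_n\operatorname{sgn}(xy)$. By uniqueness of discrete harmonic extensions,
$$v_n=y+(c_n-\delta)w\ \text{ on }Z,\qquad v_n=c_nv_{n-1}(\cdot/\delta)\ \text{ on }\delta Q.$$
The number $c_n$ minimizes the total energy
$$4\big[|Z|+2(c-\delta)(1-\delta)+(c-\delta)^2E_*\big]+c^2E(v_{n-1})$$
over $c\in\mathbb R$. Therefore
$$c_n=-\frac{1-\delta-\delta E_*}{E_*+E(v_{n-1})/4}.$$

For small $\delta$, this gives $|c_n|\ge c_*/\log(1/\delta)$ for all $n\ge1$, with an absolute constant $c_*>0$. Integrating over $\delta^nQ$, we obtain
$$\|\nabla v_n\|_p\ge\Big(\frac{c_*\,\delta^{2/p-1}}{\log(1/\delta)}\Big)^n.$$
Fix $\delta$ so small that the base exceeds one. Since $v_n-v_0=R_n(xy-v_0)$, this proves (b) for $p>2$.

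On the square, reflection shows that $\Delta:W_0^{1,p}\to W^{-1,p}$ is an isomorphism. Together with $a(R_nu,\phi)=a(u,R_n\phi)$, this shows that uniform boundedness on $W_0^{1,p'}$ implies uniform boundedness on $W_0^{1,p}$. The same meshes therefore give a counterexample for $p'<2$. ∎

*Remark.* The unboundedness in (a) and (b) persists with $h_{\max}\to0$. Tile $Q$ with small reflected copies of the meshes and extend the functions by odd reflection. The Ritz projection commutes with this extension.

### 5.3. Part (c): newest vertex bisection

Let $\Omega$ be the convex kite with vertices
$$P_1=(20,0),\qquad P_2=(-2,0),\qquad Y_\pm=(1,\pm1).$$
Start with the four triangles $(0,P_i,Y_\pm)$, with refinement edges $0P_i$. Let $\mathcal T_n$ result from bisecting the four triangles at the origin $2n$ times. Two such steps replace $(0,P,Y)$ by
$$(P,Y,P/2),\qquad(P/2,Y,Y/2),\qquad(0,P/2,Y/2).$$
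The limiting infinite mesh consists of similar layers, with vertices $2^{-k}P_i$ and $2^{-k}Y_\pm$ for $k\ge0$. We construct a singular discrete harmonic function on it.

Consider the sector spanned by $P$ and $Y$, and put $\Sigma=|\det(P,Y)|$. In (2.2), this sector contributes weight $m$ to each radial edge. The edges $2^{-k}[P,Y]$ have weight $c$, and the edges $2^{-k}[Y,P/2]$ have weight $d$. Computing the half-cotangents gives
$$m=\frac{(P-Y)\cdot(P/2-Y)}\Sigma,\qquad c=\frac{|Y|^2-|P|^2/4}\Sigma,\qquad d=\frac{|P|^2-|Y|^2}{2\Sigma}.$$
For the two types of sector, the values are
$$(m_1,c_1,d_1)=\big(\tfrac{43}5,-\tfrac{49}{10},\tfrac{199}{20}\big),\qquad(m_2,c_2,d_2)=\big(\tfrac72,\tfrac12,\tfrac12\big).$$

Seek a piecewise affine $w$ with $w(2^{-k}Y_\pm)=\mu^k$ and $w(2^{-k}P_i)=p_i\mu^k$. Put
$$s=\mu+\mu^{-1}-2,\qquad\tau_i=c_i+d_i-m_is.$$
The equations $b_z(w)=0$ become
$$\tau_ip_i=c_i+d_i/\mu\quad(i=1,2),\qquad\sum_{i=1}^2\big(\tau_i-(c_i+d_i\mu)p_i\big)=0 .$$
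If both $\tau_i$ are nonzero, they reduce to
$$\sum_{i=1}^2\Big(\tau_i-\frac{(c_i+d_i)^2+c_id_is}{\tau_i}\Big)=0.$$
For $s=247/602$, the left side is
$$\Big(\frac{213}{140}-\frac{777}{215}\Big)+\Big(-\frac{75}{172}+\frac{177}{70}\Big)=0.$$

Let $\mu\in(0,1)$ be the corresponding root. Since $\frac{17}{32}+\frac{32}{17}>2+s$, we have $\mu>\frac{17}{32}$. The integral of $|\nabla w|^p$ over layer $k$ is a positive constant times $((2\mu)^p/4)^k$. As $\mu<1$ and $(17/16)^{23}>4$,
$$w\in H^1(\Omega),\qquad\nabla w\notin L^p(\Omega)\quad(p\ge23).$$

Let $V_\infty$ be the closure in $H^1_0$ of the union of the finite element spaces $V_n$. Every $\phi\in V_n$ is an $H^1$ limit of finite combinations of interior hat functions of the infinite mesh. Indeed, multiply its values at level $k$ by $\min\{1,(2-k/N)_+\}$; the error has energy $O(1/N)$. Hence $a(w,\phi)=0$ for all $\phi\in V_\infty$.

Let $w^0$ be obtained from $w$ by setting its four boundary nodal values to zero. Then $w^0\in V_\infty$, since its interpolation error on $\mathcal T_n$ has energy $O(\mu^{2n})$. On $V_\infty$, the functional
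$$\phi\mapsto a(w^0,\phi)=a(w^0-w,\phi)$$
depends only on the restriction of $\phi$ to the outer layer. These restrictions form a finite-dimensional space. So the functional equals $\int f\phi$ for some $f\in C_c^\infty(\Omega)$ supported in that layer.

Let $u\in H_0^1$ solve $-\Delta u=f$. It is Lipschitz because $\Omega$ is convex. We have $R_nu=R_nw^0\to w^0$ in $H^1$. By lower semicontinuity, $\|\nabla R_nu\|_p\to\infty$ for $p\ge23$.

Finally, suppose that $\|\phi-R_n\phi\|_2\le C\|h^2\nabla^2\phi\|_2$ held uniformly. Fix an interior edge $e$ of the infinite mesh. Take for $\phi$ a smooth nonnegative bump of height one and radius a small multiple of $|e|$, centred at the midpoint of $e$. For large $n$ we would have $\|R_n\phi\|_2\le C|e|$, and hence
$$|e|\,|j_e(R_nu)|\le C|a(\phi,R_nu)|=C\Big|\int fR_n\phi\Big|\le C|e|.$$
Letting $n\to\infty$ would bound all the jumps of $w^0$ uniformly. But $w$ is not affine, and its jumps grow by the factor $2\mu>1$ from each layer to the next. Thus the second estimate in Theorem 1(b) fails. So does the first, which implies the second. ∎

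### 5.4. Part (d): the logarithm is necessary

Divide $Q$ into eight right isosceles triangles meeting at the origin. Bisect the eight triangles at the origin across their hypotenuses, $2n$ times. All triangles remain right isosceles, and $h_{\max}/h_{\min}$ is comparable to $2^n$. The frames
$$F_k=2^{-k}\overline Q\setminus2^{-k-1}Q,\qquad 0\le k<n,$$
are similar rings of sixteen triangles.

Let $T_0$ be a triangle at the origin, and define $g\in V$ by $a(g,v)=\partial_xv|_{T_0}$. For $1\le k<n$, let $\chi_k\in V$ equal $x$ on $2^{-k-1}Q$ and vanish outside $2^{-k}Q$. Then $b_z(\chi_k)=0$ unless $z\in F_k$, and $|b_z(\chi_k)|\le C2^{-k}$.

For every affine function $\ell$ we have $a(\ell,\chi_k)=0$. Therefore
$$1=a(g-\ell,\chi_k)=\sum_{z\in F_k}(g-\ell)(z)\,b_z(\chi_k)\le C2^{-k}\|g-\ell\|_{L^\infty(F_k)}.$$
Choose $\ell$ equal to $g$ on one triangle of $F_k$, and pass from triangle to triangle around the ring. This gives $1\le C\sum|e|^2|j_e(g)|$, where the sum is over the edges between triangles of $F_k$. Summing over $k$, we obtain
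$$\sum_e|e|^2|j_e(g)|\ge c(n-1).$$

The function $u=-\sum_e\operatorname{sgn}(j_e(g))\,|e|\,\beta_e$ satisfies $\|\nabla u\|_\infty\le C$. By (2.1),
$$\partial_xR_nu|_{T_0}=a(u,g)=\frac16\sum_e|e|^2|j_e(g)|\ge c(n-1).$$
This completes the proof of Theorem 2. ∎
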